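\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathbf e}

\title[Weak type bounds for simplices]{Nearly sharp weak type $(1,1)$ bounds \\ for the maximal operator of a simplex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Hardy--Littlewood maximal operator defined by the dilates of a simplex in $\R^n$, and we determine the growth in $n$ of its weak type $(1,1)$ constant, up to logarithmic factors. If the simplex is centered at its barycenter, the constant is $n^{1/2+o(1)}$. For a general center with barycentric coordinates $\beta$, it is $n^{1+o(1)}|\beta|$, uniformly in $\beta$. The upper bound comes from an exact mean value identity for averages over simplices, and the lower bound from Riesz products.
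\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the behavior in high dimension of maximal operators at the endpoint $p=1$. The subject goes back to E.~M.~Stein and J.-O.~Str\"omberg \cite{SS}. They proved that the maximal operator of a symmetric convex body in $\R^n$ has weak type $(1,1)$ constant $O(n\log n)$, and they asked whether the constant really grows with $n$.

For cubes it does, as J.~M.~Aldaz \cite{Aldaz} discovered. The rate of growth has remained elusive, since the published bounds leave the whole range between $n^{1/4}$ and $n\log n$ open. For Euclidean balls, much smaller upper bounds have been found recently \cite{SpSt, WYZ}. To our knowledge, there is no family of convex bodies in the literature for which the constants are shown to be unbounded and the exponent of growth is determined.

We solve this problem for the simplex, the basic nonsymmetric convex body. Since there is no center of symmetry, we allow any point of the simplex as the center of the dilations. Let $\beta\in\R^{n+1}$ be the vector of barycentric coordinates of this point. Theorem \ref{thm:upper} says that the weak type constant is at most $n|\beta|$ times a power of $\log n$, and Theorem \ref{thm:lower} gives the reverse estimate. Thus the exponent is $1/2$ at the barycenter, and it takes every value in $[1/2,1]$ as the center moves towards a vertex. Table \ref{tab} collects the bounds.

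\begin{table}[htbp]
\centering
\begin{tabular}{l|cc}
Body and center & Lower bound & Upper bound\\ \hline
Cube, center of symmetry \cite{IS, SS} & $n^{1/4}$ & $n\log n$\\
Simplex, barycenter & $n^{1/2}(\log n)^{-3/2}$ & $n^{1/2}(\log n)^{5/2}$\\
Simplex, general center & $n|\beta|(\log n)^{-3/2}$ & $n|\beta|(\log n)^{5/2}$\\
Simplex, vertex & $n$ & $n\log n$
\end{tabular}
\vspace{0.2cm}
\caption{Weak type $(1,1)$ constants in $\R^n$, up to absolute factors. The last three rows are proved here.}
\label{tab}
\end{table}

The upper bound exploits a special feature of simplices: if one facet is moved parallel to itself, the result is a homothetic simplex. This is closely related to a classical characterization of simplices, see \cite{RS}. It implies that the average of a function over a simplex is a weighted mean of its averages over the smaller simplices obtained by moving one facet. From this we get a bound for the \emph{sum of the squares} of the effects of the $n+1$ facets. A dilation moves all the facets at once, with speeds $\beta_j$, and the factor $|\beta|$ arises from the Cauchy--Schwarz inequality.

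We do not find the correct power of $\log n$, and the problem for cubes is not settled here.

\subsection*{Contents of the sections}
Section \ref{s:max} contains the definitions, the known results and our two theorems. In Section \ref{s:prelim} we introduce coordinates and prove the mean value identity, which leads to an energy inequality in Section \ref{s:energy}. Section \ref{s:local} treats radii in one dyadic interval, and the proof of Theorem \ref{thm:upper} is completed in Section \ref{s:global}. Theorem \ref{thm:lower} is proved in Section \ref{s:lower}.

\subsection*{Notation}
Throughout, $n\ge2$ and $m=n+1$. The letters $C$ and $c$ stand for positive \emph{absolute} constants, and $a\lesssim b$ means $a\le Cb$. We write $|\cdot|$ for the Euclidean norm of a vector and for the measure of a set. The standard basis of $\R^m$ is $\ee_1,\dots,\ee_m$, and $a_-=\max(-a,0)$. The Fourier transform is normalized so as to be unitary.

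\section{Maximal operators of convex bodies}\label{s:max}

\subsection{Weak type constants}
Let $K\subset\R^n$ be a compact convex set with nonempty interior and with $0\in K$. Its maximal operator is
\[
M_Kf(x)=\sup_{r>0}\frac1{|rK|}\int_{x+rK}|f(y)|\,dy .
\]
We denote by $\Theta(K)$ the best constant in the inequality
\[
\lambda\,|\{M_Kf>\lambda\}|\le\Theta(K)\,\|f\|_1,\qquad \lambda>0,\quad f\in L^1(\R^n).
\]
One has $\Theta(K)\ge1$, and $\Theta(K)$ is unchanged by invertible linear maps of $K$. The survey \cite{DGM} covers the subject up to 2018. The main facts are these.
\begin{enumerate}
\item If $K$ is symmetric, then $\Theta(K)\lesssim n\log n$ \cite{SS}. Naor and Tao \cite{NT} extended this to a class of metric measure spaces, in which it is sharp.
\item For cubes, $\Theta(K)\to\infty$ \cite{Aldaz}. Aubrun \cite{Aubrun} obtained the lower bound $c_\varepsilon(\log n)^{1-\varepsilon}$, and Iakovlev and Str\"omberg \cite{IS} raised it to $cn^{1/4}$.
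\item For Euclidean balls, the bound $O(n)$ of \cite{SS} was improved to $O(\sqrt n\log n)$ by Spector and Stockdale \cite{SpSt}, and to $O(\log\log n)$ in \cite{WYZ}. Another version of the preprint \cite{WYZ} announces a dimension-free bound.
\end{enumerate}

\subsection{Simplices}
Let $T\subset\R^n$ be a closed simplex containing $0$, with vertices $v_1,\dots,v_m$. The barycentric coordinates $\beta=(\beta_1,\dots,\beta_m)$ of the origin are defined by
\[
\sum_j\beta_jv_j=0,\qquad\sum_j\beta_j=1,\qquad\beta_j\ge0 .
\]
Notice that $m^{-1/2}\le|\beta|\le1$.

General arguments give $\Theta(T)\lesssim n\log n$; see Remark \ref{r:general}. We know of no earlier improvement of this bound, nor of any earlier unbounded lower bound at the barycenter. Our results are the following.

\begin{theorem}\label{thm:upper}
For every simplex $T\subset\R^n$ containing the origin,
\[
\Theta(T)\le C\,n\,|\beta|\,(\log n)^{5/2}.
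\]
\end{theorem}

\begin{theorem}\label{thm:lower}
For every simplex $T\subset\R^n$ containing the origin,
\[
\Theta(T)\ge c\,n\,|\beta|\,(\log n)^{-3/2}\qquad\text{and}\qquad\Theta(T)\ge n\max_j\beta_j .
\]
\end{theorem}

At the barycenter of a face with $k$ vertices one has $|\beta|=k^{-1/2}$. This gives the next statement.

\begin{corollary}
If the origin is the barycenter of $T$, then $\Theta(T)=n^{1/2+o(1)}$. If it is the barycenter of a face with $k$ vertices, then $\Theta(T)=n^{1+o(1)}k^{-1/2}$, uniformly for $1\le k\le m$.
\end{corollary}

\section{Preliminaries}\label{s:prelim}

\subsection{Coordinates}
For $b\in\R^m$ we write $\sigma(b)=\sum_jb_j$, or simply $\sigma$. Let
\[
V=\{y\in\R^m:\sigma(y)=0\},\qquad\Sigma=\{t\in[0,\infty)^m:\sigma(t)=1\}.
\]
We identify $V$ with $\R^n$ by means of the coordinates $y_1,\dots,y_n$. The resulting Lebesgue measure on $V$ is invariant under permutations of all $m$ coordinates. The map $(x,r)\mapsto x+r\beta$ from $V\times\R$ onto $\R^m$ preserves measure, and $\sigma(x+r\beta)=r$.

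If $\sigma(b)>0$, the set
\[
S(b)=\{y\in V:\ y_j\le b_j\text{ for all }j\}=b-\sigma(b)\Sigma
\]
is a simplex of volume $\sigma(b)^n/n!$. The linear isomorphism $y\mapsto-\sum_jy_jv_j$ maps $S(\beta)$ onto $T$. We may therefore assume that $T=S(\beta)\subset V$. Then $x+rT=S(x+r\beta)$, and $T\subset[-1,1]^n$.

Given $f\ge0$ on $V$, we define
\[
u(b)=u_f(b)=\frac1{|S(b)|}\int_{S(b)}f(y)\,dy,\qquad\sigma(b)>0,
\]
so that
\[
M_Tf(x)=\sup_{r>0}u(x+r\beta).
\]
By Fubini's theorem,
\begin{equation}\label{mass}
\int_Vu(x+r\beta)\,dx=\|f\|_1,\qquad r>0 .
\end{equation}
If $b_j\le b_j'$ for all $j$, then $S(b)\subset S(b')$, and hence
\begin{equation}\label{mono}
u(b')\ge\Big(\frac{\sigma(b)}{\sigma(b')}\Big)^nu(b).
\end{equation}

By monotone convergence, it suffices to prove Theorem \ref{thm:upper} when $f\ge0$ is bounded and has compact support. We assume this until the end of Section \ref{s:global}. Then $u$ is locally Lipschitz in $\{\sigma>0\}$, and its restriction to any slab $\{a\le\sigma\le a'\}$ with $a>0$ has bounded support.

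\subsection{A mean value identity}

\begin{lemma}\label{l:mean}
If $\sigma=\sigma(b)>0$, then
\begin{equation}\label{mean}
u(b)=\frac1\sigma\sum_{j=1}^m\int_0^\sigma\Big(1-\frac t\sigma\Big)^nu(b-t\ee_j)\,dt ,
\end{equation}
and the weights on the right-hand side have total mass $1$.
\end{lemma}

\begin{proof}
For $0\le t<\sigma$, a point $y\in V$ lies in $S(b-t\ee_j)$ precisely when $y\in S(b)$ and $t\le b_j-y_j$. Since $\sigma(y)=0$,
\[
\sum_j\int_0^\sigma\one_{S(b-t\ee_j)}(y)\,dt=\sum_j(b_j-y_j)\,\one_{S(b)}(y)=\sigma\,\one_{S(b)}(y).
\]
Integrate this against $f$, and use $|S(b-t\ee_j)|=(1-t/\sigma)^n|S(b)|$. The total mass of the weights is $m/(n+1)=1$.
\end{proof}

\section{An energy inequality}\label{s:energy}

Lemma \ref{l:mean} says that $u$ is harmonic for a Markov chain on the set of simplices. The quadratic variation of a positive martingale below a given height is controlled by its $L^1$ norm, see \cite{Burk}. The next proposition is the version of this principle that we need.

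Let $\phi$ be the continuous function on $[0,\infty)$ which is $0$ on $[0,1/4]$, affine on $[1/4,1/2]$ and $1$ on $[1/2,\infty)$. We set
\[
g=\phi(u).
\]
For an interval $I\subset(0,\infty)$, define
\[
\mathcal E_f(I)=\sum_{j=1}^m\int_{\sigma(b)\in I}\frac m{\sigma^2}\int_0^\sigma\Big(1-\frac t\sigma\Big)^n\,|g(b)-g(b-t\ee_j)|^2\,dt\,db .
\]

\begin{proposition}\label{p:energy}
One has $\mathcal E_f\big((0,\infty)\big)\le8\|f\|_1$.
\end{proposition}

\begin{proof}
Let $\Phi(s)=\int_0^s\phi$, so that $0\le\Phi(s)\le s$. Since $\phi$ is nondecreasing and $4$-Lipschitz,
\[
\Phi(s')-\Phi(s)-\phi(s)(s'-s)\ge\frac18\,|\phi(s')-\phi(s)|^2,\qquad s,s'\ge0 .
\]
We take $s=u(b)$ and $s'=u(b-t\ee_j)$, and average with the weights in \eqref{mean}. The linear term disappears, and we obtain
\begin{multline}\label{jensen}
\frac1{8\sigma}\sum_j\int_0^\sigma\Big(1-\frac t\sigma\Big)^n|g(b)-g(b-t\ee_j)|^2\,dt\\
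\le\frac1\sigma\sum_j\int_0^\sigma\Big(1-\frac t\sigma\Big)^n\Phi\big(u(b-t\ee_j)\big)\,dt-\Phi\big(u(b)\big).
\end{multline}
Set
\[
h(r)=\int_V\Phi\big(u(x+r\beta)\big)\,dx,\qquad H(r)=\frac m{r^m}\int_0^rs^nh(s)\,ds .
\]
Both functions take values in $[0,\|f\|_1]$, by \eqref{mass}. Further, $H$ is locally absolutely continuous, with $H'(r)=(m/r)\big(h(r)-H(r)\big)$.

Translation by $-t\ee_j$ maps the hyperplane $\{\sigma=r\}$ onto $\{\sigma=r-t\}$ and preserves measure. Thus the integral of the right-hand side of \eqref{jensen} over $\{\sigma=r\}$ equals $H(r)-h(r)$. Multiplying by $m/r$ and integrating over $[a,a']$, we get
\[
\frac18\,\mathcal E_f([a,a'])\le H(a)-H(a')\le\|f\|_1 .
\]
Now let $a\to0$ and $a'\to\infty$.
\end{proof}

\section{The weak type $(1,1)$ for radii in a dyadic interval}\label{s:local}

In this section we prove the main estimate of the paper.

\begin{proposition}\label{p:local}
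For every $\rho>0$,
\begin{multline*}
\Big|\Big\{x\in V:\sup_{\rho\le r\le2\rho}u(x+r\beta)>1\Big\}\Big|\\
\lesssim m|\beta|\,(\log m)^2\,\|f\|_1^{1/2}\Big(\mathcal E_f\big([\rho/2,4\rho]\big)+\frac{\|f\|_1}m\Big)^{1/2}.
\end{multline*}
\end{proposition}

When $f$ is replaced by $f(\rho\,\cdot)$, the function $u$ becomes $u(\rho\,\cdot)$. The measure of the level set, the norm $\|f\|_1$ and the energy of the corresponding interval are then all multiplied by $\rho^{-n}$. So we may assume that $\rho=1$.

Let $\chi$ be the continuous function on $\R$ which equals $1$ on $[1,3]$, vanishes outside $(1/2,4)$ and is affine on the two remaining intervals. We define
\[
G(b)=\chi(\sigma(b))\,g(b),\qquad\Omega=\{b:\ 1/2<\sigma(b)<4,\ u(b)>1/4\},
\]
with $G=0$ where $\sigma\le0$. Then $G$ is a Lipschitz function with compact support in $\R^m$. By \eqref{mass},
\begin{equation}\label{omega}
0\le G\le\one_\Omega,\qquad|\Omega|\le14\|f\|_1 .
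\end{equation}
We also write $\ell=1/(4m)$ and
\[
\Delta^j_tG(b)=G(b)-G(b-t\ee_j),\qquad\kappa_j=\frac1\ell\int_0^\ell\|\Delta_t^jG\|_2^2\,dt .
\]

\begin{lemma}\label{l:G}
One has $\partial_jG\ge-\ell^{-1}\one_\Omega$ almost everywhere, for each $j$. Moreover,
\begin{equation}\label{kappa}
\sum_j\kappa_j\lesssim\mathcal E_f([1/2,4])+\|f\|_1/m .
\end{equation}
\end{lemma}

\begin{proof}
From \eqref{mono} we see that $\partial_ju\ge-nu/\sigma\ge-2nu$ where $\sigma\ge1/2$. Since $|\chi'|\le2$ and $0\le u\,\phi'(u)\le2\cdot\one_{\{u>1/4\}}$, it follows that
\[
\partial_jG\ge-(2+4n)\one_\Omega\ge-4m\,\one_\Omega .
\]

For $0<t<\ell$, write
\[
\Delta_t^jG(b)=\chi(\sigma)\big(g(b)-g(b-t\ee_j)\big)+\big(\chi(\sigma)-\chi(\sigma-t)\big)\,g(b-t\ee_j).
\]
The first term is supported in $\{1/2\le\sigma\le4\}$, where $(1-t/\sigma)^n\ge1/2$ and $m/\sigma^2\ge m/16$. Its total contribution to $\sum_j\kappa_j$ is therefore at most $C\mathcal E_f([1/2,4])$.

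The second term is bounded by $2t\,g(b-t\ee_j)$ and vanishes unless $1/4<\sigma-t<4$. Since $g^2\le4u$, its squared $L^2$ norm is at most $Cm^{-2}\|f\|_1$, by \eqref{mass}. Summing over $j$, we arrive at \eqref{kappa}.
\end{proof}

The quantity $\kappa_j$ measures the effect of translations of length comparable to $\ell$. We shall need much shorter translations as well, and the one-sided bound for $\partial_jG$ makes it possible to control them.

\begin{lemma}\label{l:short}
For all $t>0$ and all $j$,
\[
\|\Delta_t^jG\|_2^2\lesssim m\,t\,\kappa_j^{1/2}\,|\Omega|^{1/2}.
\]
\end{lemma}

\begin{proof}
We fix $j$ and omit it from $\Delta_t^j$, $\partial_j$ and $\kappa_j$. Split $G=A+W$, where
\[
A(b)=\frac1\ell\int_0^\ell G(b-s\ee_j)\,ds,\qquad W=\frac1\ell\int_0^\ell\Delta_sG\,ds .
\]
Then $\|W\|_2\le\kappa^{1/2}$, $\|A\|_2\le|\Omega|^{1/2}$ and $\partial A=\ell^{-1}\Delta_\ell G$. Averaging the inequality $\|\Delta_\ell G\|_2\le\|\Delta_sG\|_2+\|\Delta_{\ell-s}G\|_2$ over $0<s<\ell$ gives $\|\Delta_\ell G\|_2\le2\kappa^{1/2}$. Hence
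\[
\|\Delta_tA\|_2^2\le t\|\partial A\|_2\cdot2\|A\|_2\le4\,\frac t\ell\,\kappa^{1/2}|\Omega|^{1/2}.
\]

To deal with $W$, we first observe that
\[
(\partial W)_-\le\ell^{-1}\big(\one_\Omega+|\Delta_\ell G|\big)
\]
by Lemma \ref{l:G}. In view of \eqref{omega}, this implies $\|(\partial W)_-\|_2\le3\ell^{-1}|\Omega|^{1/2}$.

For real numbers $a,a'$ one has $(a-a')^2\le2\,\big|\,a|a|-a'|a'|\,\big|$. The function $W|W|$ is Lipschitz with compact support, so its derivative $2|W|\,\partial W$ has integral $0$. Consequently,
\begin{align*}
\|\Delta_tW\|_2^2&\le2\,\big\|\Delta_t(W|W|)\big\|_1\le2t\,\big\|\partial(W|W|)\big\|_1\\
&=8t\int|W|\,(\partial W)_-\,db\le24\,\frac t\ell\,\kappa^{1/2}|\Omega|^{1/2}.
\end{align*}
The lemma follows.
\end{proof}

Next we recall, with its proof, a standard estimate for the logarithmic capacity of an interval. Let
\[
w(\omega)=1+\min(|\omega|,m),\qquad\omega\in\R .
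\]

\begin{lemma}\label{l:cap}
If $\gamma\in L^2(\R)$ equals $1$ on an interval of length $1/(2m)$, then
\[
1\lesssim\log m\int|\widehat\gamma(\omega)|^2\,w(\omega)\,d\omega .
\]
\end{lemma}

\begin{proof}
The mean of $\gamma$ over the interval is $1$. By Parseval's formula,
\[
1\lesssim\int|\widehat\gamma(\omega)|\,\min\big(1,4m/|\omega|\big)\,d\omega .
\]
We apply the Cauchy--Schwarz inequality and notice that
\[
\int\frac{\min(1,4m/|\omega|)^2}{w(\omega)}\,d\omega\le2\log(1+m)+32 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:local}]
Let $E$ be the level set in the statement, with $\rho=1$. If $x\in E$, then $u(x+r_0\beta)>1$ for some $r_0\in[1,2]$. Because of \eqref{mono}, we have $u(x+r\beta)>e^{-1/2}>1/2$ for $r_0\le r\le r_0+1/(2m)$. The function $r\mapsto G(x+r\beta)$ thus equals $1$ on this interval.

We apply Lemma \ref{l:cap} to this function and integrate in $x$. By Plancherel's theorem,
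\begin{equation}\label{trace}
|E|\lesssim\log m\int_{\R^m}|\widehat G(\xi)|^2\,w(\beta\cdot\xi)\,d\xi .
\end{equation}

We now separate the variables. Set $\beta_j'=\beta_j+1/m$, so that $\sum_j\beta_j'=2$ and $|\beta'|\le2|\beta|$. Then
\begin{equation}\label{subadd}
\min(|\beta\cdot\xi|,m)\le\sum_j\beta_j'\,\min(|\xi_j|,m^2).
\end{equation}
Indeed, this is the triangle inequality if all $|\xi_j|\le m^2$, and otherwise the right-hand side is at least $m$.

Since $\int_a^\infty(1-\cos s)\,s^{-2}\,ds\gtrsim\min(1,1/a)$ for $a>0$, we have
\[
\min(|\xi_j|,m^2)\lesssim\int_{m^{-2}}^\infty|1-e^{-it\xi_j}|^2\,\frac{dt}{t^2}.
\]
Using Lemma \ref{l:short} for $t\le1$ and \eqref{omega} for $t>1$, we conclude that
\begin{align*}
\int|\widehat G(\xi)|^2\min(|\xi_j|,m^2)\,d\xi&\lesssim\int_{m^{-2}}^\infty\|\Delta_t^jG\|_2^2\,\frac{dt}{t^2}\\
&\lesssim m\,(\log m)\,\kappa_j^{1/2}|\Omega|^{1/2}+|\Omega| .
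\end{align*}
We insert this and \eqref{subadd} in \eqref{trace}. The Cauchy--Schwarz inequality in $j$ yields
\[
|E|\lesssim m|\beta|\,(\log m)^2\,|\Omega|^{1/2}\Big(\sum_j\kappa_j\Big)^{1/2}+|\Omega|\log m .
\]
It remains to apply \eqref{omega} and \eqref{kappa}. The last term is absorbed because $m^{1/2}|\beta|\ge1$.
\end{proof}

\section{The weak type $(1,1)$ for all radii}\label{s:global}

Here we finish the proof of Theorem \ref{thm:upper}. That only radii within a factor $n^C$ of each other can interact is the localization principle of Naor and Tao \cite{NT}, which is implicit in \cite{SS}. As $T$ is not the ball of a metric, we give a direct proof.

Let $R=2^\nu$ be the smallest power of $2$ with $R\ge4n^2$. For $k\in\mathbb Z$, set
\[
M^{(k)}f(x)=\sup_{R^k\le r\le R^{k+1}}u_f(x+r\beta).
\]

\begin{lemma}\label{l:loc}
Suppose that $B\ge1$ and that $|\{M^{(k)}f>1\}|\le B\|f\|_1$ for all $k$ and all $f$. Then $\Theta(T)\lesssim B$.
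\end{lemma}

\begin{proof}
Let $\mathcal Q$ be the family of maximal dyadic cubes in $V=\R^n$ over which the mean of $f$ exceeds $1$. Then $f\le1$ almost everywhere outside these cubes, and $\sum_{Q\in\mathcal Q}|Q|\le\|f\|_1$. We write $s(Q)$ for the side of $Q$, and $Q^*$ for the concentric cube with side $(1+1/n)s(Q)$. The union $U$ of the cubes $Q^*$ has measure at most $e\|f\|_1$.

Let $f_k$ be the restriction of $f$ to the union of those $Q\in\mathcal Q$ for which $R^{k-1}<s(Q)\le R^{k+2}$. Then $\sum_k\|f_k\|_1\le3\|f\|_1$.

Fix $x\notin U$ and $r\in[R^k,R^{k+1}]$, and put $b=x+r\beta$. If $s(Q)>R^{k+2}$, the $\ell^\infty$ distance from $x$ to $Q$ is at least $s(Q)/(2n)>r$. So $Q$ does not meet $S(b)$.

Consider next the cubes $Q\in\mathcal Q$ with $s(Q)\le R^{k-1}$ that meet $S(b)$. Their dyadic parents have side at most $d=r/(2n^2)$, and are therefore contained in the simplex
\[
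S\big(b+d\,(1,\dots,1,n)\big).
\]
This simplex has volume $(1+1/n)^n|S(b)|\le e|S(b)|$. The mean of $f$ over each parent is at most $1$, and the maximal parents are disjoint. Hence these cubes contribute at most $e$ to $u_f(b)$.

Altogether $u_f(b)\le1+e+u_{f_k}(b)$, so that
\[
\{M_Tf>5\}\subset U\cup\bigcup_k\,\{M^{(k)}f_k>1\}.
\]
The right-hand side has measure at most $(e+3B)\|f\|_1$. By homogeneity, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
The interval $[R^k,R^{k+1}]$ is the union of $\nu\lesssim\log m$ intervals $[\rho,2\rho]$, and the corresponding intervals $[\rho/2,4\rho]$ have bounded overlap. We add the estimates given by Proposition \ref{p:local}. The Cauchy--Schwarz inequality and Proposition \ref{p:energy} lead to
\begin{align*}
|\{M^{(k)}f>1\}|&\lesssim m|\beta|\,(\log m)^2\,\nu^{1/2}\,\|f\|_1^{1/2}\Big(\|f\|_1+\frac\nu m\|f\|_1\Big)^{1/2}\\
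&\lesssim m|\beta|\,(\log m)^{5/2}\,\|f\|_1 .
\end{align*}
Now apply Lemma \ref{l:loc}.
\end{proof}

\begin{remark}\label{r:general}
By \eqref{mono}, $M^{(k)}f$ is at most $e$ times the maximum of $O(n\log n)$ single averages, with radii in geometric progression of ratio $1+1/n$. Thus \eqref{mass} and Lemma \ref{l:loc} give $\Theta(T)\lesssim n\log n$ for every $\beta$. This is better than Theorem \ref{thm:upper} when $|\beta|\ge(\log n)^{-3/2}$, in particular at a vertex.
\end{remark}

\section{Lower bounds}\label{s:lower}

In this section we prove Theorem \ref{thm:lower}. As in \cite{Aldaz, Aubrun, IS}, we test the operator on periodic data of product type. Those papers use a lattice of point masses. We use a Riesz product with random frequencies, so that the averages for many different radii are concentrated on different sets.

We may assume that $\beta_1\ge\dots\ge\beta_m$. Let $D$ be a random point uniformly distributed in $\Sigma$, so that
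\[
u_f(x+r\beta)=\E f(x+r\beta-rD).
\]

Suppose that $f\ge0$ is bounded and periodic in each of the variables $y_1,\dots,y_n$. We denote the mean over a period cell by $\langle\cdot\rangle$, and we let $M^\flat f=\sup_{0<r\le2}u_f(\cdot+r\beta)$. Then
\begin{equation}\label{periodic}
\lambda\,\big\langle\one_{\{M^\flat f>\lambda\}}\big\rangle\le\Theta(T)\,\langle f\rangle,\qquad\lambda>0 .
\end{equation}
To see this, apply the weak type inequality to the restriction of $f$ to the cube $[-a-2,a+2]^n$, consider only points of $[-a,a]^n$, and let $a\to\infty$.

\begin{lemma}\label{l:one}
One has $\Theta(T)\ge n\beta_1$.
\end{lemma}

\begin{proof}
Let $0<\varepsilon<1$, and let $f$ be the $1$-periodic function of $y_1$ which equals $\varepsilon^{-1}\one_{[-\varepsilon,0]}$ on $(-1,0]$. Then $\langle f\rangle=1$. For $-\beta_1<x_1<0$ we choose $r=|x_1|/\beta_1<1$, and get
\[
M^\flat f(x)\ge\varepsilon^{-1}\,\mathbb P(rD_1\le\varepsilon)\ge\varepsilon^{-1}\big(1-(1-\varepsilon)^n\big).
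\]
The last quantity tends to $n$ as $\varepsilon\to0$, and the lemma follows from \eqref{periodic}.
\end{proof}

The following comparison with independent exponential variables is of a well-known type; see \cite{DF}.

\begin{lemma}\label{l:exp}
Let $m\ge6$ and $1\le k\le\lceil m/2\rceil$. The density of $(mD_1,\dots,mD_k)$ on $[0,\infty)^k$ is at most $3\exp(-t_1-\dots-t_k)$.
\end{lemma}

\begin{proof}
Put $q=n-k\ge m/4$ and $s=t_1+\dots+t_k$. The density equals
\[
\frac{n!}{q!\,m^k}\Big(1-\frac sm\Big)^q
\]
for $s\le m$, and vanishes for $s>m$. Its product with $e^s$ is maximal at $s=k+1$. By Stirling's inequalities,the maximum is
\[
\frac{m!\,e^m}{m^m}\cdot\frac{q^qe^{-q}}{q!}\le\frac{e\sqrt m}{\sqrt{2\pi q}}\le3 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
The second inequality is Lemma \ref{l:one}. To prove the first, we set
\[
L=2^{16}\log m,\qquad\delta=\frac{\sqrt L}{m|\beta|},\qquad\varepsilon_j=m\delta\beta_j=\frac{\sqrt L\,\beta_j}{|\beta|}.
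\]
If $\varepsilon_1>1$, Lemma \ref{l:one} gives $\Theta(T)\ge n|\beta|/\sqrt L$, which is enough. If $\delta>1/4$, the trivial bound $\Theta(T)\ge1$ is enough. So we assume that all $\varepsilon_j\le1$ and that $\delta\le1/4$; in particular $m\ge12$. Let $N=\lfloor1/\delta\rfloor$, so that $4\le N\le m$ and $N\ge1/(2\delta)$.

Let $J$ be the set of $j\le\lceil m/2\rceil$ with $\beta_j>0$. Since the $\beta_j$ are nonincreasing,
\begin{equation}\label{eps}
L/2\le\sum_{j\in J}\varepsilon_j^2\le L .
\end{equation}
Given numbers $\theta_j\in[1,2]$, to be chosen later, we define
\[
f(y)=\prod_{j\in J}\big(1+\cos\omega_jy_j\big),\qquad\omega_j=\frac{2\pi\theta_j}{\delta\beta_j}.
\]
For $p=1,\dots,N$, let $r_p=1+p\delta\in[1,2]$ and $u_p(x)=u_f(x+r_p\beta)$. Then $\langle u_p\rangle=\langle f\rangle=1$.

We first bound $u_p$ by a product. If $X$ is a standard exponential variable and $z>0$, then
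\[
\E\cos(s-zX)=(1+z^2)^{-1/2}\cos(s-\arctan z).
\]
Lemma \ref{l:exp} therefore shows that $u_p\le3w_p$, where
\[
w_p(x)=\prod_{j\in J}\Big(1+a_{pj}\cos\big(\omega_j(x_j+\beta_j)+2\pi p\,\theta_j-\varphi_{pj}\big)\Big).
\]
Here $a_{pj}=(1+z_{pj}^2)^{-1/2}$ and $\varphi_{pj}=\arctan z_{pj}$, with
\[
z_{pj}=\frac{\omega_jr_p}m\in\Big[\frac{2\pi}{\varepsilon_j},\frac{8\pi}{\varepsilon_j}\Big].
\]
It follows that
\begin{equation}\label{ampl}
\frac{\varepsilon_j}{26}\le a_{pj}\le\varepsilon_j,\qquad0<\frac\pi2-\varphi_{pj}<\frac16 .
\end{equation}
Together with \eqref{eps}, this gives
\begin{equation}\label{second}
\langle u_p^2\rangle\le9\prod_{j\in J}\big(1+a_{pj}^2/2\big)\le\Lambda:=9e^L .
\end{equation}

Next, we make the functions $u_p$ almost disjointly supported. Consider $F(s)=1+a\cos s$ and $F'(s)=1+a'\cos(s+\psi)$, with $0\le a,a'\le1$. Since $(\sqrt F-\sqrt{F'})^2\ge(F-F')^2/8$, the means over a period satisfy
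\[
\big\langle\sqrt{FF'}\big\rangle=1-\frac12\big\langle(\sqrt F-\sqrt{F'})^2\big\rangle\le1-\frac{aa'}{16}\,(1-\cos\psi).
\]
We apply this to the $j$-th factors of $w_p$ and $w_{p'}$, where $p\ne p'$. By \eqref{ampl}, their phase difference $\psi$ satisfies
\[
\cos\psi\le\cos\big(2\pi(p-p')\theta_j\big)+1/6 .
\]
Now let the $\theta_j$ be independent and uniformly distributed in $[1,2]$. The last cosine has expectation $0$. Using \eqref{ampl} and \eqref{eps} again, we obtain
\[
\E_\theta\big\langle\sqrt{w_pw_{p'}}\big\rangle\le\prod_{j\in J}\Big(1-\frac56\cdot\frac{\varepsilon_j^2}{16\cdot26^2}\Big)\le\exp\big(-2^{-15}L\big)=m^{-2}.
\]
We can thus fix the $\theta_j$ in such a way that
\begin{equation}\label{disjoint}
\sum_{p\ne p'}\big\langle\sqrt{u_pu_{p'}}\big\rangle\le\frac{3N^2}{m^2}\le\frac N4 .
\end{equation}

The sets
\[
E_p=\{x:\ u_p(x)\le4\Lambda,\ \text{ and }\ u_p(x)>u_{p'}(x)\ \text{ for all }p'\ne p\}
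\]
are pairwise disjoint. Where $u_p\le u_{p'}$ one has $u_p\le\sqrt{u_pu_{p'}}$, and \eqref{second} implies $\langle u_p\one_{\{u_p>4\Lambda\}}\rangle\le1/4$. Hence, by \eqref{disjoint},
\[
\big\langle\min(M^\flat f,4\Lambda)\big\rangle\ge\sum_p\langle u_p\one_{E_p}\rangle\ge N-\frac N4-\frac N4=\frac N2 .
\]
On the other hand, \eqref{periodic} yields
\[
\big\langle\min(M^\flat f,4\Lambda)\big\rangle\le1+\int_1^{4\Lambda}\frac{\Theta(T)}\lambda\,d\lambda\le1+(L+4)\,\Theta(T).
\]
Since $N\ge4$, we conclude that
\[
\Theta(T)\ge\frac N{4(L+4)}\gtrsim\frac{m|\beta|}{L^{3/2}},
\]
and the theorem is proved.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aldaz} J.~M.~Aldaz, The weak type $(1,1)$ bounds for the maximal function associated to cubes grow to infinity with the dimension, \emph{Ann. of Math.} 173 (2011), 1013--1023.

\bibitem{Aubrun} G.~Aubrun, Maximal inequality for high-dimensional cubes, \emph{Confluentes Math.} 1 (2009), 169--179.

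\bibitem{Burk} D.~L.~Burkholder, Distribution function inequalities for martingales, \emph{Ann. Probab.} 1 (1973), 19--42.

\bibitem{DGM} L.~Deleaval, O.~Gu\'edon and B.~Maurey, Dimension free bounds for the Hardy--Littlewood maximal operator associated to convex sets, \emph{Ann. Fac. Sci. Toulouse Math.} 27 (2018), 1--198.

\bibitem{DF} P.~Diaconis and D.~Freedman, A dozen de Finetti-style results in search of a theory, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 23 (1987), 397--423.

\bibitem{IS} A.~S.~Iakovlev and J.-O.~Str\"omberg, Lower bounds for the weak type $(1,1)$ estimate for the maximal function associated to cubes in high dimensions, \emph{Math. Res. Lett.} 20 (2013), 907--918.

\bibitem{NT} A.~Naor and T.~Tao, Random martingales and localization of maximal inequalities, \emph{J. Funct. Anal.} 259 (2010), 731--779.

\bibitem{RS} C.~A.~Rogers and G.~C.~Shephard, The difference body of a convex body, \emph{Arch. Math.} 8 (1957), 220--233.

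\bibitem{SpSt} D.~Spector and C.~B.~Stockdale, The weak-type $(1,1)$ bound for the Hardy--Littlewood maximal function is $O(\sqrt n\log n)$, arXiv:2609.05377.

\bibitem{SS} E.~M.~Stein and J.-O.~Str\"omberg, Behavior of maximal functions in $\R^n$ for large $n$, \emph{Ark. Mat.} 21 (1983), 259--269.

\bibitem{WYZ} Z.~Wang, J.~Yu, F.~Zhang, X.~Zhang and S.~Zhao, The Lebesgue differentiation theorem in infinite dimensions, arXiv:2612.15441.

\end{thebibliography}

\end{document}
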